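\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bF}{{\mathbb F}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Tb}{{\overline T}}
\newcommand{\Fil}{{\mathrm{Fil}}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Ker}{{\mathrm{Ker}}}
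\newcommand{\Sel}{{\mathrm{Sel}}}
\newcommand{\Sym}{{\mathrm{Sym}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Symp}{{\mathrm{Sp}}}
\newcommand{\ord}{{\mathrm{ord}}}

\begin{document}
\title{Bloch--Kato Selmer groups of all tensorial constructions\\ after a single twist}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}

\begin{abstract}
We show that one character of finite order can control the Bloch--Kato Selmer groups of an entire Tannakian category. Consider the ordinary $p$-adic Galois lattices of a number field which have a given level and whose ordinary filtrations are opposed modulo $p$, as the two filtrations of a Hodge structure are. We construct a character $\chi$ such that the twists by $\chi$ of all these lattices, of every rank and every weight, have Selmer groups of the smallest possible dimension. Without any local hypothesis, the same construction gives the vanishing of $H^2$ predicted by Jannsen.

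In particular, for every non-CM elliptic curve over $\bQ$ and almost every ordinary prime, there is one Dirichlet character after twisting by which the rank part of the Bloch--Kato conjecture holds for all symmetric powers at all non-central integers, and all central Selmer groups vanish. We also treat abelian varieties, tensor products of congruent newforms, and newforms with $a_p=0$. Finally, we obtain abelian varieties without complex multiplication for which the $2$-adic Selmer ranks of all odd degree cohomology groups of all powers are determined.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a number field and $V$ a geometric $p$-adic representation of $G_F$, pure of weight $w$, where $\bQ_p(1)$ has weight $-2$. The rank part of the Bloch--Kato conjecture \cite{BK90,FPR94} asserts that
\begin{equation}\label{BK}
\ord_{s=0}L(V^*(1),s)=\dim H^1_f(F,V)-\dim H^0(F,V).
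\end{equation}
For $w\geq 0$ it predicts $H^1_f(F,V)=0$. The weights $w\leq -2$ are tied to these by the formula \cite[II.2.2.2]{FPR94}
\begin{equation}\label{duality}
\dim H^1_f(F,V)-\dim H^1_f(F,V^*(1))=\delta(V)+\dim H^0(F,V)-\dim H^0(F,V^*(1)),
\end{equation}
in which
\[
\delta(V)=\sum_{v\mid p}\dim D_{\mathrm{dR},F_v}(V)/\Fil^0-\sum_{u\mid\infty}\dim H^0(F_u,V).
\]

\begin{dfn}
We say that $V$ is \emph{minimal in weight $w$} if $H^0(F,V)=H^0(F,V^*(1))=0$ and
\[
H^1_f(F,V)=0\ \text{ when } w\geq -1,\qquad H^1_f(F,V^*(1))=0\ \text{ when } w\leq -1.
\]
In the second case $\dim H^1_f(F,V)=\delta(V)$. Minimality passes to direct sums and direct summands.
\end{dfn}

A motive comes with infinitely many tensorial constructions, and their Selmer groups are understood only for a thin set of them. For modular forms, Euler systems reach constructions of small rank (see for example \cite{Kat04,LZ19}). The Taylor--Wiles method reaches adjoint representations, which have weight $0$ \cite{NT23,AHTW26}.

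Our starting point is the work of Min \cite{Min26}, which addresses Greenberg's question on the Selmer groups of congruent motives. Using congruences of prismatic $F$-gauges, Min transfers the vanishing theorem of \cite{AHTW26} and proves \eqref{BK} for twists of $\Sym^{30}V_g\otimes(\Sym^{30}V_f)^*$. Here $f$ is a particular newform and $g$ is constructed so as to be highly congruent to it. The required depth of the congruence depends on the Hodge--Tate weights, and a vanishing theorem is needed as input. So each $g$ serves only finitely many constructions.

In this paper we keep the motive fixed and use the congruence between a character of order $p$ and the trivial character. No vanishing theorem is needed as input, and one character serves all constructions.

\subsection{General results}

Let $p$ be odd. Fix a finite set $S$ of places of $F$ containing those above $p\infty$, and a finite Galois extension $L/F$ which is unramified outside $S$ and contains $\mu_p$. A \emph{lattice of level $(S,L)$} is a finite free $\calO_E$-module $T$, for any finite extension $E\subset\overline\bQ_p$ of $\bQ_p$, with a continuous action of $G_{F,S}$ such that $G_L$ acts trivially on $T/pT$. These lattices are stable under tensor products, duals and Tate twists. Put $V=T[1/p]$ and $\Tb=T/\varpi T$, where $\varpi$ is a uniformizer of $E$. We write $T_\chi,V_\chi$ for the twists by a character $\chi$, enlarging $E$ when necessary.

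Our first result needs no condition at $p$.

\begin{mainthm}\label{main-H2}
There are infinitely many characters $\chi$ of $G_F$ of finite order such that
\[
H^2(G_{F,\Sigma},V_\chi)=0\qquad\text{for every lattice $T$ of level $(S,L)$.}
\]
Here $\Sigma$ consists of $S$ and the places where $\chi$ ramifies. In particular, the weak Leopoldt conjecture over the cyclotomic $\bZ_p$-extension holds for all the $V_\chi$.
\end{mainthm}

This is the vanishing conjectured by Jannsen \cite{Jan89} for twists of \'etale cohomology. The Selmer groups are subtler, because they depend on the position of the global classes relative to the local conditions at $p$.

Call $T$ \emph{ordinary} if, for every place $\fp\mid p$ of $\overline F$, there is a decreasing $G_\fp$-stable filtration $\Fil_\fp^\bullet V$ such that an open subgroup of inertia acts on the $i$-th graded piece by $\chi_{\mathrm{cyc}}^i$. This filtration is unique, and it induces filtrations on $T$ and $\Tb$.

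\begin{dfn}\label{Hodge}
A \emph{frame} consists of the following places of $\overline F$ above $p$:
\begin{itemize}
\item one place $\fp_u$ for each real place $u$ of $F$, together with a complex conjugation $c_u\in G_F$ at $u$;
\item two places $\fp_u,\fp'_u$ for each complex place $u$.
\end{itemize}
We require that exactly $[F_v:\bQ_p]$ of these $[F:\bQ]$ places lie above each $v\mid p$. For real $u$, put $\fp_u'=c_u\fp_u$.

An ordinary lattice $T$ is \emph{Hodge of weight $w$} for the frame if, for each $u\mid\infty$, there is a decomposition of vector spaces
\[
\Tb=\bigoplus_{a+b=-w}\Tb^{a,b}\qquad\text{with}\qquad
\Fil^i_{\fp_u}\Tb=\bigoplus_{a\geq i}\Tb^{a,b},\qquad
\Fil^i_{\fp'_u}\Tb=\bigoplus_{b\geq i}\Tb^{a,b}.
\]
\end{dfn}

Hodge lattices are stable under tensor products, duals and Tate twists, so the condition only has to be checked on generators. For an ordinary elliptic curve over $\bQ$, it says that the chosen complex conjugation moves the kernel of reduction in the $p$-torsion.

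\begin{mainthm}\label{main}
Fix $S$, $L$ and a frame. There are infinitely many characters $\chi$ as in Theorem \ref{main-H2} with the following property. For every integer $w$ and every lattice $T$ of level $(S,L)$ which is Hodge of weight $w$, the representation $V_\chi$ is minimal in weight $w$. If $w\geq-1$, then even $H^1_f(F,V_\chi/T_\chi)=0$.
\end{mainthm}

There is no bound on the rank, the Hodge--Tate weights or the coefficient field of $T$. No automorphy is assumed, and $p$ may ramify in $F$.

The proof imitates the complex $V^{c=1}\to V_{\mathrm{dR}}/\Fil^0$ which computes Deligne cohomology. That map is injective or surjective according to the sign of $w+1$, for all motives at once, because of the Hodge decomposition. We show that the position of the global classes inside the local cohomology at $p$ can be prescribed modulo $\varpi$, functorially in $\Tb$ (Proposition \ref{prescribe}). We then choose it so that, for $F=\bQ$, the map defining the Selmer group reduces to $\Tb^{c=-1}\to\Tb/\Fil^1$.

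\begin{rmk}
Controlling a Selmer group by twists of order $p$ is the method of Mazur and Rubin \cite{MR10,MR18}. Smith \cite{Smi22} has proved distribution theorems in such families for a wide class of Galois modules. For simultaneous results on finitely many newforms, see \cite{KN23,FN26}. These works concern finitely many representations at a time, and even density one results cannot be combined for infinitely many. The new points here are the functorial prescription and the use of opposed filtrations. The density argument in Lemma \ref{graph} is adapted from Khare, Larsen and Ramakrishna \cite{KLR05}. A twist of order prime to $p$ is also used in \cite{Min26} to kill local cohomology.
\end{rmk}

\subsection{Applications}

We say that a character $\chi$ \emph{minimizes} a set of pure semisimple representations if $W_\chi$ is minimal in weight $w$ for every $w$ and every object $W$ of weight $w$ in the Tannakian category over $\overline\bQ_p$ generated by this set and $\overline\bQ_p(1)$. Fix $\overline\bQ_p\simeq\mathbb C$. For a newform $f$ of weight $k\geq2$, let $V_f$ be its Galois representation, normalized to have weight $1-k$, and $\overline\rho_f$ its reduction.

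\begin{mainthm}\label{main-examples}
Let $p$ be odd. Each of the following sets is minimized by infinitely many characters of finite order.
\begin{enumerate}
\item The Tate module $V_pA$ of a principally polarized abelian variety $A$ of dimension $g$ over any number field $F$. We assume that $A$ has good ordinary reduction above $p$ and that the image of $G_F$ on $A[p]$ contains $\Symp_{2g}(\bF_p)$.
\item The representations $V_f$ of $G_\bQ$ for $f\in\calF$, where $\calF$ is the set of all $p$-ordinary newforms of level dividing $N$ and of any weight $\geq2$ whose reduction is one of $\overline\rho_1,\dots,\overline\rho_r$. We assume that $p\nmid N$, that $p\geq4r$, and that each $\overline\rho_i$ has image containing $\SL_2(\bF_p)$ and is not scalar on $G_{\bQ_p}$.
\item The representation $V_f|_{G_F}$, where $F$ is imaginary quadratic with $p$ inert, and $f$ has level prime to $p$, weight $k\not\equiv1\pmod{p+1}$ and $a_p(f)=0$.
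\end{enumerate}
\end{mainthm}

Case (3) is non-ordinary. It covers elliptic curves over $\bQ$ at all supersingular primes $p\geq5$, and the source newform of \cite{Min26} at $p=31$. In case (2) the $L$-functions are available.

\begin{cor}\label{cor-BK}
Let $\chi$ be a Dirichlet character as in Theorem \ref{main-examples}(2). Let
\[
W=\Sym^aV_f\otimes\Sym^bV_g(j)\otimes\chi,\qquad f,g\in\calF,\quad a,b\geq0,\quad j\in\bZ.
\]
If $W$ has weight $\neq-1$, then \eqref{BK} holds for $W$. If $W$ has weight $-1$, then $H^1_f(\bQ,W)=0$.
\end{cor}

By the large image theorems \cite{Ser72,Rib85}, this applies to every non-CM newform of weight $\geq 2$ at all but finitely many of its ordinary primes.

A variant at $p=2$ produces a quadratic character, which can be absorbed into the variety.

\begin{mainthm}\label{main-quadratic}
Let $A$ be an abelian variety of dimension $g$ over a number field $F_0$, with good ordinary reduction above $2$. Assume that $A$ is an elliptic curve with $A(F_0)[2]=0$, or that $A$ is principally polarized with mod $2$ image $\Symp_{2g}(\bF_2)$. Then there are a finite extension $F/F_0$ and infinitely many quadratic twists $B$ of $A_F$ such that
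\[
H^i_{\text{\rm\'et}}(B^n_{\overline F},\bQ_2(j))
\]
is minimal in weight $i-2j$ for all $n\geq1$, all odd $i$ and all $j\in\bZ$.
\end{mainthm}

In particular, the groups $H^1_f(F,H^{2j-1}(B^n_{\overline F},\bQ_2(j)))$, which conjecturally measure null-homologous cycles, vanish for every power of $B$ and every codimension.

\begin{rmk}
The character $\chi$ is constructed, and we prove nothing about a character given in advance. In weight $-1$ we prove the vanishing of the Selmer group, but not the non-vanishing of the central value which \eqref{BK} then predicts.
\end{rmk}

\section{Prescribing global classes modulo $p$}\label{sec-mod-p}

This section is devoted to Proposition \ref{prescribe}. Until Section \ref{sec-quadratic} the prime $p$ is odd. Put $\Gamma=\Gal(L/F)$, $d=[F:\bQ]$ and $d_v=[F_v:\bQ_p]$, and let $r_2$ be the number of complex places of $F$. We write $H^1(F_p,-)=\bigoplus_{v\mid p}H^1(F_v,-)$. For class field theory, the duality theorems and the Euler characteristic formulas, see \cite{NSW08}.

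\subsection{The twist of order prime to $p$}

\begin{dfn}
A character $\psi:G_F\to\overline\bQ_p^\times$ of finite order $m$ is \emph{admissible} if $m$ is prime to $2p|\Gamma|$, if $-1$ is not a power of $p$ modulo $m$, and if $\psi|_{G_{F_v}}\neq1$ for every finite $v\in S$.
\end{dfn}

Such characters exist. Take a prime $f>2p|\Gamma|$ and a prime divisor $m$ of $(p^f-1)/(p-1)$. Then $p$ has odd order $f$ modulo $m$, and $m>f$. The Grunwald--Wang theorem gives a character of order $m$ which is nontrivial at each finite $v\in S$.

Fix an admissible $\psi$ and add to $S$ the places where it ramifies. It remains admissible. Let $K$ be the compositum of $L$ and the field cut out by $\psi$. Then $\Delta=\Gal(K/F)$ equals $\Gamma\times C$ with $C$ cyclic of order $m$. Let $k\subset\overline\bF_p$ be the field generated by the values of $\overline\psi$.

The characters $\overline\psi,\overline\psi^{-1},1$ of $C$ cut out three direct factors
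\[
R=k[\Gamma],\qquad R',\qquad R_0=\bF_p[\Gamma]
\]
of the ring $\Omega=\bF_p[\Delta]$. They are distinct by admissibility. The $R$-component of an $\Omega$-module $Y$ is denoted $Y_R$. All modules are finite left modules. An $R$-module $M$ is a Galois module, on which $g\in G_F$ acts by $\overline\psi(g)g$. Since $M^C=0$ and $p\nmid m$, we have $H^i(\Delta,M)=0$ for all $i$. The same holds for the Cartier dual $M^\vee(1)$.

\begin{lem}\label{local}
Let $\fp$ be a place of $\overline F$ above a finite place $v\in S$, and let $\Gamma_\fp\subset\Gamma$ be its decomposition group. Let $M$ be a $k[\Gamma_\fp]$-module, with Galois action as above. Then $H^0(F_v,M)=H^2(F_v,M)=0$. If $v\nmid p$, then $H^1(F_v,M)=0$. If $v\mid p$, there is an isomorphism $H^1(F_v,M)\simeq M^{d_v}$ which is functorial in $M$.
\end{lem}

\begin{proof}
We have $\Delta_\fp=\Gamma_\fp\times C_v$ with $C_v\neq1$, and $C_v$ has no invariants on $M$ or on $M^\vee(1)$. This gives the vanishing of $H^0$ and $H^2$. Inflation and restriction give
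\[
H^1(F_v,M)=\Hom_{\Delta_\fp}(K_\fp^\times,M).
\]
By the Euler characteristic formula, this group is zero for $v\nmid p$ and has order $|M|^{d_v}$ for $v\mid p$.

The functor $H^1(F_v,-)$ is exact, so the module $k[\Gamma_\fp]\otimes_{\bZ[\Delta_\fp]}K_\fp^\times$ which represents it is projective. A projective module is determined by the number of its homomorphisms to each simple module. Hence this one is free of rank $d_v$.
\end{proof}

For a finite place $v$ put $H_v=(K\otimes_FF_v)^\times/p$. Let $c_u$ be a complex conjugation at each real place $u$, and set
\[
P=\bigoplus_{v\mid p}H_{v,R},\qquad P_\infty=\bigoplus_{u\text{ real}}R(1-c_u)\ \oplus\ R^{r_2}.
\]
For $R$-modules $M$ we then have
\[
\Hom_R(P,M)=H^1(F_p,M),\qquad \Hom_R(P_\infty,M)=\bigoplus_{u\text{ real}}M^{c_u=-1}\oplus M^{r_2}.
\]
The module $P_\infty$ is projective, and $P\simeq R^d$ by Lemma \ref{local}.

Let $\theta:G_F\to\bF_p$ be a character which is trivial at every place of $S$. Suppose that the set $Q$ of its ramified primes consists of primes split completely in $K$. For $q\in Q$ we have $H^1(F_q,M)=H^1(F_q,\bF_p)\otimes M$. Define
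\[
\Sel_\theta(M)=\{x\in H^1(G_{F,S\cup Q},M)\ :\ x_q\in\theta_q\otimes M\text{ for all }q\in Q\}.
\]

\begin{prop}\label{prescribe}
Let $\beta:P\to P_\infty$ be any surjection of $R$-modules. There are infinitely many $\theta$ as above such that, for every $R$-module $M$, localization at $p$ maps $\Sel_\theta(M)$ isomorphically onto
\[
\calG_\beta(M):=\beta^*\Hom_R(P_\infty,M)\subseteq H^1(F_p,M).
\]
\end{prop}

\subsection{Units and auxiliary primes}

Choose a finite set $Q_0$ of primes outside $S$, split completely in $K$, such that the primes above them generate the class group of $K$. Put
\[
S_0=S\cup Q_0,\qquad H=\bigoplus_{v\in S_0,\ v\nmid\infty}H_v,\qquad U=\calO_{K,S_0}^\times/p.
\]
The field $K$ has no nontrivial unramified abelian extension split above $S_0$. By Kummer theory, $U\to H$ is therefore injective.

By Lemma \ref{local}, we can write $H_R=P\oplus I\oplus J$. Here $I$ comes from the local units above $Q_0$ and $J$ from uniformizers above $Q_0$. Both are isomorphic to $R^{Q_0}$. In particular $H_R$ is free.

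\begin{lem}\label{units}
We have $H_R/U_R\simeq P_\infty\oplus R^{Q_0}$. Consequently $U_R$ is a direct summand of $H_R$, and it is isomorphic to the direct summand $N:=\Ker(\beta)\oplus J$.
\end{lem}

\begin{proof}
By class field theory, $H_R/U_R$ represents $H^1(G_{F,S_0},-)$ on $R$-modules.

A class in $H^1(G_{F,S_0},M^\vee(1))$ which is trivial at $S_0$ restricts to zero on $G_K$, so it is zero. Poitou--Tate duality and Lemma \ref{local} now give
\[
H^2(G_{F,S_0},M)=\bigoplus_{q\in Q_0}H^2(F_q,M)\simeq M^{Q_0}.
\]
This is exact in $M$, and $H^0$ vanishes. Hence $H^1(G_{F,S_0},-)$ is exact and $H_R/U_R$ is projective.

The global Euler characteristic formula gives
\[
|H^1(G_{F,S_0},M)|=|M|^{|Q_0|}\cdot|\Hom_R(P_\infty,M)|,
\]
which proves the first assertion. As $H_R/N\simeq P_\infty\oplus I$, the second follows from the Krull--Schmidt theorem.
\end{proof}

Identify $\mu_p$ with $\bF_p$. Let $(\ ,\ )_v$ be the perfect pairing on $H_v$ given by the sum of the Hilbert symbols above $v$. It is skew-symmetric and satisfies $(gx,gy)_v=\omega(g)(x,y)_v$, where $\omega$ is the mod $p$ cyclotomic character. Since $\omega$ is trivial on $C$, the $R$-component pairs only with the $R'$-component, and the $R_0$-component pairs only with itself. Put
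\[
[x,y]_v=\sum_{g\in\Delta}(g^{-1}x,y)_v\,g\in\Omega.
\]
This is $\Omega$-linear in $x$, and $[y,x]_v=-[x,y]_v^\dagger$ for the anti-involution $g^\dagger=\omega(g)g^{-1}$. The latter exchanges $R$ and $R'$ and preserves $R_0$. Write $[\ ,\ ]$ for the resulting pairing on $H$. By perfectness, every $R$-linear map $H_R\to R$ has the form $[-,e']$ with $e'\in H_{R'}$.

For $t\in H$, let $\calP_t$ be the set of primes $\fq$ of $K$ with the following two properties. The prime $q$ of $F$ below $\fq$ is outside $S_0$ and splits completely in $K$. The ideal $\fq\calO_{K,S_0}$ has a generator $a$ whose image in $H$ is $t$. Such a generator is unique up to $p$-th powers.

For such a pair $(\fq,a)$ we have $H_q=\Omega\otimes(K_\fq^\times/p)$ and $K_\fq=F_q$. Define
\[
\theta_\fq:F_q^\times\to\bF_p,\quad y\mapsto(y,a)_q,\qquad\qquad
\ell_\fq=1\otimes\theta_\fq:H_q\to\Omega,
\]
where $y$ is embedded diagonally in $H_q$ in the first formula.

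Two units above $q$ have trivial Hilbert symbol. So $\ell_\fq(x)=[x,a]_q$ whenever $x$ is a unit, and $\ell_\fq$ maps the unit subgroup of $H_q$ isomorphically onto $\Omega$. Let $u\in U$, and let $\fq'\in\calP_{t'}$, with generator $a'$, lie over a prime different from $q$. Hilbert reciprocity gives
\begin{equation}\label{reciprocity}
\ell_\fq(u)=-[u,t],\qquad \ell_{\fq'}(a)^\dagger=\ell_\fq(a')+[t',t].
\end{equation}

The element $\ell_\fq(a)$ involves the residue symbols of $a$ at the conjugates of $\fq$. It is a kind of spin in the sense of \cite{FIMR13}, and we do not try to control it. We will only need to know its value in advance.

\begin{lem}\label{graph}
There is a function $s:H\to\Omega$ with the following property. Let $t_1,\dots,t_r\in H$, and let $b_{ij}\in\Omega$ for $i<j$. Then there are primes $\fq_i\in\calP_{t_i}$, with generators $a_i$, such that
\[
\ell_{\fq_i}(a_i)=s(t_i),\qquad \ell_{\fq_i}(a_j)=b_{ij}\quad(i<j).
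\]
They can be chosen above distinct primes of $F$ and outside any given finite set.
\end{lem}

\begin{proof}
Fix auxiliary primes $\mathfrak r_1,\dots,\mathfrak r_h$ as above, lying over distinct primes of $F$. By class field theory, $(H\oplus\Omega^h)/U$ is the Galois group of an abelian extension of $K$. Up to sign, the Frobenius of a further prime with generator $a'$ is the class of $(a',(\ell_{\mathfrak r_i}(a'))_i)$. Recall that $U$ injects into $H$, and that the primes of $K$ of degree one over $F$ have density one. Chebotarev's theorem thus shows that $\calP_t$ has positive density, and that $(\ell_{\mathfrak r_i}(a'))_i$ is equidistributed in $\Omega^h$ as the prime varies in $\calP_t$.

Choose $s(t)$ such that $\calA_t=\{\fq\in\calP_t:\ell_\fq(a)=s(t)\}$ has positive upper density.

Let $\calA\subseteq\calP_t$ have positive upper density and let $b\in\Omega$. We claim that, for all but finitely many $\mathfrak r$, the set $\{\fq'\in\calA:\ell_{\mathfrak r}(a')=b\}$ has positive upper density. Suppose that there are $h$ exceptions $\mathfrak r_i$ over distinct primes. Up to a set of density zero, every prime in $\calA$ then satisfies $\ell_{\mathfrak r_i}(a')\neq b$ for all $i$. So the upper density of $\calA$ is at most $(1-|\Omega|^{-1})^h$. This bounds $h$ and proves the claim.

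By the claim, we can choose $\fq_1\in\calA_{t_1}$ so that, for every $j>1$, the condition $\ell_{\fq_1}(a')=b_{1j}$ cuts out a subset of $\calA_{t_j}$ of positive upper density. Repeat the argument with these subsets to choose $\fq_2$, and so on.
\end{proof}

\subsection{The twist of order $p$}

\begin{proof}[Proof of Proposition \ref{prescribe}]
We add primes which have the effect of replacing $U_R$ by $N$.\\

\noindent\emph{Step 1: the classes $t_i$.}
Fix a basis $e_1,\dots,e_n$ of $H_R$, so that $H_R=R^n$. By Lemma \ref{units}, we can choose an idempotent endomorphism $\Phi$ of $H_R$ with kernel $N$, and an isomorphism $\iota:U_R\to N$. The map $\Phi+\iota:U_R\to R^n$ extends to $H_R$. So there are $e_i'\in H_{R'}$ with
\[
\Phi(u)+\iota(u)=(-[u,e_i'])_{1\leq i\leq n}\qquad(u\in U_R).
\]
Put $t_i=e_i+e_i'$ for $i\leq n$, and $t_i=0$ for $n<i\leq3n$. Note that $[u,t_i]=[u,e'_i]$ for $u\in U_R$ and $i\leq n$.\\

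\noindent\emph{Step 2: the primes.}
We apply Lemma \ref{graph} to $t_1,\dots,t_{3n}$. By \eqref{reciprocity}, the $R'$-component of $b_{ij}$ can be chosen to give any prescribed $R$-component of $\ell_{\fq_j}(a_i)$. So we may prescribe the $R$-components of $\ell_{\fq_i}(a_j)$ for all $i\neq j$. We take the $R_0$-components of the $b_{ij}$ to be zero. As the $t_i$ have no $R_0$-component, \eqref{reciprocity} shows that $\ell_{\fq_i}(a_j)$ then has no $R_0$-component for any $i\neq j$.

Let $\Psi$ be the endomorphism of $R^{3n}=H_R^3$ which sends the $j$-th basis vector to the $R$-component of $(\ell_{\fq_i}(a_j))_i$. Its diagonal entries are known before the primes are chosen. On the three copies of $H_R$ they form diagonal endomorphisms $D$, $\sigma$ and $\sigma$. All other entries are at our disposal. We can therefore arrange that
\begin{equation}\label{matrix}
\Psi(x,y,z)=\bigl(Dx+(\Phi-D)y,\ \ \sigma y+z,\ \ x+(\sigma^2-1)y+\sigma z\bigr).
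\end{equation}
Let $Q=\{q_1,\dots,q_{3n}\}$ be the set of primes of $F$ below the $\fq_i$.\\

\noindent\emph{Step 3: the character.}
For an idele $y$ of $F$, put
\[
\theta(y)=\sum_v(y_v,a_1\cdots a_{3n})_v.
\]
This is trivial on $F^\times$ by reciprocity, so it defines a character of $G_F$. It is unramified outside $S_0\cup Q$.

The image of $F_v^\times$ in $H_v$ lies in the $R_0$-component. The $a_j$ have no such component at $v\in S_0$, so $\theta$ is trivial there. For $j\neq i$, the unit $a_j$ has no such component at $q_i$. Hence the local component of $\theta$ at $q_i$ is $\theta_{\fq_i}$, which is ramified. Since $Q$ can avoid any finite set, we obtain infinitely many $\theta$.\\

\noindent\emph{Step 4: the Selmer group.}
A class in $H^1(G_{F,S\cup Q},M)$ is an $\Omega$-linear map $H\oplus\bigoplus_{q\in Q}H_q\to M$ which kills $I$, $U$ and the $a_j$. It belongs to $\Sel_\theta(M)$ exactly when its restriction to each $H_{q_i}$ factors through $\ell_{\fq_i}$. Thus $\Sel_\theta(M)$ consists of the maps $X\to M$ killing the image of $I$, where $X$ is the cokernel of
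\[
U_R\oplus H_R^3\to H_R\oplus H_R^3,\qquad
(u,x,y,z)\mapsto\bigl(u+x,\ (\Phi u+\iota u,0,0)+\Psi(x,y,z)\bigr).
\]

For fixed $x$, the last two coordinates of \eqref{matrix} depend bijectively on $(y,z)$. They vanish exactly when $y=x$ and $z=-\sigma x$, and then the first coordinate is $\Phi x$. So $X$ is also the cokernel of
\[
U_R\oplus H_R\to H_R\oplus H_R,\qquad (u,x)\mapsto\bigl(u+x,\ \Phi(u+x)+\iota u\bigr).
\]
The image of this map is the sum of the graph of $\Phi$ and $0\oplus N$. Hence $(h,h')\mapsto\Phi h-h'$ identifies $X$ with $H_R/N$. On the first summand it induces the natural projection.

It follows that $\Sel_\theta$ is represented by $H_R/(N+I)=P/\Ker(\beta)$, and that localization at $p$ corresponds to the projection from $P$.
\end{proof}

\section{Comparison with Bloch--Kato Selmer groups}\label{sec-comparison}

We will prove Theorems \ref{main-H2} and \ref{main} in this section. Let $\psi$ be admissible, and let $\beta$ and $\theta$ be as in Proposition \ref{prescribe}. Fix a primitive $p$-th root of unity $\zeta\in\overline\bQ_p$ and put
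\[
\chi=\psi\cdot\zeta^\theta,\qquad\Sigma=S\cup Q.
\]
Let $T$ be any lattice of level $(S,L)$, with $E$ containing the values of $\chi$. As $\chi\equiv\psi\pmod\varpi$, the Galois module $M=T_\chi/\varpi$ is just $\Tb$, regarded as an $R$-module.

\subsection{Lifting to characteristic zero}

The next lemma is the reason why nothing depends on the rank or the weights of $T$.

\begin{lem}\label{dominate}
For $q\in Q$ we have $H^1(F_q,V_\chi)=0$. The image of $H^1(F_q,T_\chi)$ in $H^1(F_q,M)$ lies in $\theta_q\otimes M$.
\end{lem}

\begin{proof}
An element of inertia acts on $V_\chi$ by $\zeta$. So $H^0$, $H^2$ and hence $H^1$ of $V_\chi$ vanish. Thus $H^1(F_q,T_\chi)=H^0(F_q,V_\chi/T_\chi)$, and this group is killed by $\zeta-1$. Let $\rho$ denote the action on $T$. Every class is then represented by a cocycle
\[
g\longmapsto\frac{\zeta^{\theta(g)}\rho(g)-1}{\zeta-1}\,x,\qquad x\in T.
\]
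Since $q$ splits in $L$, we have $\rho(g)\equiv1\pmod p$. Also $\varpi$ divides $p/(\zeta-1)$, because $p$ is odd. So the cocycle reduces to $g\mapsto\theta(g)\overline x$.
\end{proof}

\begin{prop}\label{lift}
We have $H^2(G_{F,\Sigma},V_\chi)=0$. The map $H^1(G_{F,\Sigma},T_\chi)\to H^1(F_p,T_\chi)$ is a split injection of free modules, and its reduction is the inclusion $\calG_\beta(M)\subseteq H^1(F_p,M)$.
\end{prop}

\begin{proof}
By Lemma \ref{local}, the module $H^1(F_p,T_\chi)$ is free with reduction $H^1(F_p,M)$. The module $H^1(G_{F,\Sigma},T_\chi)$ is free because $H^0(F,M)=0$. By Lemma \ref{dominate}, its reduction injects into $\Sel_\theta(M)\simeq\calG_\beta(M)$. By the Euler characteristic formula, its rank is
\[
\sum_{u\text{ real}}\dim V^{c_u=-1}+r_2\dim V+\dim H^2(G_{F,\Sigma},V_\chi)=\dim\calG_\beta(M)+\dim H^2(G_{F,\Sigma},V_\chi).
\]
So $H^2$ vanishes and the injection is an isomorphism.
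\end{proof}

\begin{proof}[Proof of Theorem \ref{main-H2}]
Take any surjection $\beta$ and apply Proposition \ref{lift}. The second Iwasawa cohomology module of $T_\chi$ has coinvariants $H^2(G_{F,\Sigma},T_\chi)$. These are finite, so the module is torsion, which is the weak Leopoldt conjecture.
\end{proof}

Now assume that $V$ is de Rham above $p$. Let $H^1_f(F_v,T_\chi)$ be the preimage of $H^1_f(F_v,V_\chi)$. Let $\calL\subseteq H^1(F_p,M)$ be the reduction of the saturated submodule $\bigoplus_{v\mid p}H^1_f(F_v,T_\chi)$.

\begin{cor}\label{criterion}
We have $H^0(F,V_\chi)=H^0(F,(V_\chi)^*(1))=0$. Moreover:
\begin{enumerate}
\item If $\calG_\beta(M)\cap\calL=0$, then $H^1_f(F,V_\chi)=0$ and $H^1_f(F,V_\chi/T_\chi)=0$.
\item If $\calG_\beta(M)+\calL=H^1(F_p,M)$, then $H^1_f(F,(V_\chi)^*(1))=0$.
\end{enumerate}
\end{cor}

\begin{proof}
The groups $H^0$ vanish already modulo $\varpi$. By Lemmas \ref{local} and \ref{dominate}, we have $H^1(F_v,V_\chi)=0$ for $v\in\Sigma$ not above $p$. So $H^1_f(F,V_\chi)$ is the kernel of
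\[
H^1(G_{F,\Sigma},V_\chi)\to\bigoplus_{v\mid p}H^1(F_v,V_\chi)/H^1_f(F_v,V_\chi).
\]
By Proposition \ref{lift} and Nakayama's lemma, this map is injective in case (1) and surjective in case (2). Recall from \cite[Corollary 3.8.4]{BK90} that a de Rham representation $W$ satisfies
\begin{equation}\label{local-dim}
\dim H^1_f(F_v,W)=\dim H^0(F_v,W)+\dim D_{\mathrm{dR},F_v}(W)/\Fil^0.
\end{equation}
Hence the dimension of the source minus that of the target is $\delta(V_\chi)$. So (2) follows from \eqref{duality}.

It remains to treat $V_\chi/T_\chi$ in case (1). The $\varpi$-torsion of $H^1(F,V_\chi/T_\chi)$ is $H^1(F,M)$. At each place $v$, the preimage in $H^1(F_v,M)$ of the local condition for $V_\chi/T_\chi$ is the reduction of $H^1_f(F_v,T_\chi)$. So the $\varpi$-torsion of $H^1_f(F,V_\chi/T_\chi)$ lies in $\Sel_\theta(M)$ and localizes into $\calL$. It is therefore zero.
\end{proof}

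\subsection{Hodge lattices}

\begin{proof}[Proof of Theorem \ref{main}]
We first choose $\beta$, using only the frame. For each $v\mid p$, fix a place $\fp\mid v$ and an isomorphism $H^1(F_v,M)\simeq M^{d_v}$ as in Lemma \ref{local}. The $d_v$ places of the frame above $v$ have the form $g_1\fp,\dots,g_{d_v}\fp$. Compose the $i$-th coordinate with the image of $g_i$ in $\Gamma$. This gives an isomorphism
\begin{equation}\label{coordinates}
H^1(F_p,M)\simeq\bigoplus_{u\text{ real}}M\ \oplus\bigoplus_{u\text{ complex}}M^2,
\end{equation}
functorial in the $R$-module $M$, with one coordinate for each place of the frame.

Consider the subfunctor which is $M^{c_u=-1}$ at each real $u$ and the diagonal of $M^2$ at each complex $u$. It is isomorphic to $\Hom_R(P_\infty,-)$. By Yoneda's lemma it equals $\calG_\beta$ for a surjection $\beta$. Let $\chi$ be any of the characters attached to this $\beta$.

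Now let $T$ be Hodge of weight $w$. Ordinary representations are de Rham \cite{PR94}. By Lemma \ref{local} and \eqref{local-dim}, we have $H^1_f(F_v,V_\chi/\Fil^1_\fp)=0$. Hence $H^1_f(F_v,V_\chi)\subseteq H^1(F_v,\Fil^1_\fp V_\chi)$. Equality holds, since both sides have dimension $d_v\dim\Fil^1_\fp V$. Using Lemma \ref{local} again, we get
\[
\calL=\bigoplus_{v\mid p}H^1(F_v,\Fil^1_\fp M).
\]
Write $M_u=\Fil^1_{\fp_u}M$ and $M'_u=\Fil^1_{\fp_u'}M$. The isomorphism of Lemma \ref{local} is functorial for the inclusion $\Fil^1_\fp M\subseteq M$ of $k[\Gamma_\fp]$-modules. So \eqref{coordinates} identifies $\calL$ with
\[
\bigoplus_{u\text{ real}}M_u\ \oplus\bigoplus_{u\text{ complex}}(M_u\oplus M'_u).
\]

Suppose $w\geq-1$. No pair $(a,b)$ with $a+b=-w$ has $a,b\geq1$, so $M_u\cap M_u'=0$. For complex $u$, the diagonal then meets $M_u\oplus M'_u$ trivially. For real $u$ we have $M'_u=c_uM_u$, so $M^{c_u=-1}\cap M_u\subseteq M_u\cap M_u'=0$. Hence $\calG_\beta(M)\cap\calL=0$.

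Suppose $w\leq-1$. Every such pair has $a\geq1$ or $b\geq1$, so $M_u+M_u'=M$. For complex $u$, the diagonal and $M_u\oplus M_u'$ then span $M^2$. For real $u$, each element of $M$ has the form
\[
y+c_uz=(y+z)+(c_uz-z),\qquad y,z\in M_u,
\]
and so lies in $M_u+M^{c_u=-1}$. Hence $\calG_\beta(M)+\calL=H^1(F_p,M)$. Corollary \ref{criterion} finishes the proof.
\end{proof}

\section{Global examples}

In this section we prove Theorem \ref{main-examples} and Corollary \ref{cor-BK}. In each case the generators are semisimple (by Faltings' theorem, or by the irreducibility of $V_f$). So every irreducible object of the Tannakian category is a direct summand of a Tate twist of a tensor product of generators and their duals. It suffices to treat these tensor products. In cases (1) and (2) we therefore only need one level and one frame for which all generators have Hodge lattices.

\subsection{Ordinary abelian varieties and newforms}

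\begin{proof}[Proof of Theorem \ref{main-examples}(1)]
Take $L=F(A[p])$ and let $S$ contain the bad places. The lattice $T_pA$ is ordinary, and each $\Fil^1_\fp A[p]$ is Lagrangian. It is Hodge of weight $-1$ precisely when the Lagrangians at $\fp_u$ and $\fp'_u$ are complementary for each $u$.

The group $\Symp_{2g}(\bF_p)$ is transitive on Lagrangians. So, starting from any frame, we can give each of its places any Lagrangian we like by passing to a conjugate place. This settles the complex places. For real $u$, the two eigenspaces of $c_u$ are Lagrangian. Choose $\fp_u$ so that its Lagrangian $Y$ is transverse to both. Then $Y\cap c_uY$ is $c_u$-stable and contains no eigenvector, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-examples}(2)]
By \cite{Hid86}, the number of $p$-ordinary newforms of level dividing $N$ and weight $k$ is bounded independently of $k$. These forms are permuted by $\Gal(\overline\bQ_p/\bQ_p)$. So their coefficients generate extensions of $\bQ_p$ of bounded degree, and all lie in one finite extension $E$.

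Choose a stable $\calO_E$-lattice $T_f$ for each $f\in\calF$. The fields cut out by the $T_f/p$ have bounded degree and are unramified outside $Np\infty$. By Hermite's theorem, all $T_f$ have a common level $(S,L)$.

Fix $\fp\mid p$. The lattice $T_f$ is ordinary \cite{Wil88}, and $\Fil^1_\fp\Tb_f$ is a $G_\fp$-stable line in one of the $\overline\rho_i$. It is Hodge for the frame $(\fp,c)$ precisely when $c$ moves this line. Each $\overline\rho_i$ has at most two $G_\fp$-stable lines over $\overline\bF_p$. So it suffices to find a complex conjugation which moves at most $2r$ given lines.

Let $c$ be any complex conjugation. It has exactly two eigenlines in each $\overline\rho_i$ that occurs. Every orbit of $\SL_2(\bF_p)$ on $\mathbb P^1(\overline\bF_p)$ has at least $p+1$ elements. Hence a given line is fixed by $\gamma c\gamma^{-1}$ for a proportion at most $2/(p+1)$ of the $\gamma\in\Gamma$. Since $4r<p+1$, some conjugate of $c$ moves all the lines.
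\end{proof}

\subsection{A non-ordinary case}

\begin{proof}[Proof of Theorem \ref{main-examples}(3)]
Let $v$ be the place above $p$, so that $F_v=\bQ_{p^2}$. Since $a_p(f)=0$, the restriction of $V_f$ to $G_{F_v}$ is a sum of two crystalline characters. They are unramified twists of the $(k-1)$-st powers of the two conjugate Lubin--Tate characters \cite[\S3.1]{Bre03}. Their reductions are distinct because $p+1\nmid k-1$. So a stable lattice $T_f$ splits as a $G_{F_v}$-module, once $E$ is large enough.

Let $T$ be a Tate twist of a tensor product of copies of $T_f$ and its dual, of weight $w$. Then $T|_{G_{F_v}}$ is a direct sum of lattices $\calO_E(\eta)$ of rank one. With the convention that $\bQ_p(1)$ has Hodge--Tate weight $-1$, each $\eta$ has two Hodge--Tate weights, whose sum is $w$.

Choose a level for $T_f|_{G_F}$ and an admissible character $\psi_1$, and let $E$ contain its values. Each module $H^1(F_v,\calO_E(\eta\psi_1))$ is free of rank two. Let $\calL_\eta$ be the reduction of its submodule $H^1_f$. By \eqref{local-dim}, the dimension of $\calL_\eta$ is the number of negative Hodge--Tate weights of $\eta$. It is at most $1$ if $w\geq-1$, and at least $1$ if $w\leq-1$. The residue field of $E$ is finite, so only finitely many pairs $(\overline\eta,\calL_\eta)$ occur as $T$ varies. Let $h$ be their number.

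Choose a character $\psi_2$ of large prime order $m_2>h$ which is trivial at $v$. Then $\psi=\psi_1\psi_2$ is admissible. The field $\bF=\bF_p(\overline\psi)$ has more than $h$ elements.

Through the isomorphism $H^1(F_v,M)\simeq M^2$ of Lemma \ref{local}, each pair $(\overline\eta,\calL_\eta)$ with $\dim\calL_\eta=1$ gives a line in $\overline\bF_p^2$. Choose a line $\Lambda\subset\bF^2$ different from all of them. There is a surjection $\beta:P\simeq R^2\to R=P_\infty$ with $\calG_\beta(M)=M\otimes_\bF\Lambda$. Let $\chi$ be attached to $\psi$ and $\beta$.

We have $\chi=\psi_1$ on $G_{F_v}$. Thus $\calL=\bigoplus\calL_\eta$, and $\calG_\beta(M)$ is the sum of the copies of $\Lambda$ in the corresponding planes. In each plane, $\Lambda$ and $\calL_\eta$ meet trivially if $w\geq-1$, and they span if $w\leq-1$. Now apply Corollary \ref{criterion}.
\end{proof}

\subsection{The analytic side}

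\begin{proof}[Proof of Corollary \ref{cor-BK}]
Let $w$ be the weight of $W$. The case $w=-1$ is part of minimality. The forms in $\calF$ are not CM, so their symmetric power lifts exist and are cuspidal \cite[Theorem A]{NT21}. Hence there are unitary cuspidal representations $\Pi,\Pi'$ with
\[
L(W^*(1),s)=L(s+1+w/2,\Pi\times\Pi'),\qquad L(W,s)=L(s-w/2,\Pi^\vee\times\Pi'^\vee).
\]
These Rankin--Selberg $L$-functions satisfy the usual functional equation. At real points $\geq1$ they do not vanish, and they are holomorphic except for a pole at $1$ when $\Pi'\simeq\Pi^\vee$ \cite{JS81,Sha81,MW89}. For $w=0$ such a pole would force $H^0(\bQ,W)\neq0$, and for $w=-2$ it would force $H^0(\bQ,W^*(1))\neq0$. Minimality excludes both.

If $w\geq0$, both sides of \eqref{BK} are therefore zero.

If $w\leq-2$, the completed $L$-function of $W$ is finite and nonzero at $s=0$. By the functional equation, $\ord_{s=0}L(W^*(1),s)$ is the order of the pole at $0$ of the archimedean factor of $W^*(1)$. We compare this with $\delta(W)$, one Hodge type at a time. The Hodge types of $W$ are $(-x,-y)$ with $x+y=-w\geq2$.
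\begin{itemize}
\item A pair of types $(-x,-y),(-y,-x)$ with $x>y$ contributes $\Gamma_{\mathbb C}(s+1-y)$. This has a pole at $0$ exactly when $y\geq1$. The pair contributes $1$ to $\delta(W)$ in that case, and $0$ otherwise.
\item A line of type $(-x,-x)$, on which complex conjugation acts in $W$ by $\epsilon$, contributes $\Gamma_{\mathbb R}(s+1-x+e)$. Here $e\in\{0,1\}$ and $(-1)^{e+x}=\epsilon$. This has a pole at $0$ exactly when $\epsilon=-1$. The line contributes $1$ to $\delta(W)$ in that case, and $0$ otherwise.
\end{itemize}
So the order of vanishing is $\delta(W)$, which equals $\dim H^1_f(\bQ,W)$ by minimality.
\end{proof}

\section{Quadratic twists}\label{sec-quadratic}

We finally prove Theorem \ref{main-quadratic}. There is now no character $\psi$, and the problem is self-dual. So the global classes will form a Lagrangian, and we show that it can be prescribed.

\subsection{Prescribing a Lagrangian}

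Let $F$ be a number field containing $\mu_4$. Let $S$ be a finite set of places, containing those above $2\infty$, such that $\calO_{F,S}$ is principal. As $-1$ is a square, the quadratic Hilbert symbols $(\ ,\ )_v\in\bF_2$ are alternating. Their sum is a symplectic form $\langle\ ,\ \rangle$ on $H=\bigoplus_{v\in S}F_v^\times/2$. The group $U=\calO_{F,S}^\times/2$ injects into $H$, as in Section \ref{sec-mod-p}. It is Lagrangian by reciprocity and the unit theorem.

\begin{lem}\label{Lagrangian}
Let $\Lambda\subset H$ be a Lagrangian and let $0\neq\xi\in\Lambda$. There are infinitely many classes $\alpha\in F^\times/2$ with image $\xi$ in $H$ and with the following property. Let $Q$ be the set of primes outside $S$ at which $\alpha$ has odd valuation. Then the group
\[
Y=\{x\in\calO_{F,S\cup Q}^\times/2\ :\ (x,\alpha)_q=0\text{ for all }q\in Q\}
\]
maps isomorphically onto $\Lambda$.
\end{lem}

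\begin{proof}
There is a symplectic basis $e_i,f_i$ of $H$ such that $\Lambda$ is spanned by the $e_i$, and $U$ by one vector from each pair. The span $\Lambda'$ of the $e_i+f_i$ is a Lagrangian transverse to both. Let $\Phi$ be the projection onto $\Lambda'$ with kernel $\Lambda$. Then
\begin{equation}\label{polar}
\langle x,\Phi y\rangle+\langle y,\Phi x\rangle=\langle x,y\rangle.
\end{equation}

Choose a basis $h_1,\dots,h_r$ of $H$ with sum $\xi$. By Chebotarev's theorem, we can choose successively prime elements $a_j$ of $\calO_{F,S}$, generating distinct primes $q_j$ outside any given finite set, such that $a_j$ has image $h_j$ and
\[
(a_i,a_j)_{q_i}=\langle h_i,\Phi h_j\rangle\qquad(i<j).
\]
By reciprocity and \eqref{polar}, this formula holds for all $i\neq j$. Reciprocity also gives $(u,a_i)_{q_i}=\langle h_i,u\rangle$ for $u\in U$.

Put $\alpha=a_1\cdots a_r$. Let $x=u\prod_ja_j^{n_j}$ and $y=\sum_jn_jh_j$. Since $\Phi\xi=0$, we have
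\[
(x,\alpha)_{q_i}=\langle h_i,u\rangle+\sum_j(n_j+n_i)\langle h_i,\Phi h_j\rangle=\langle h_i,u+\Phi y\rangle.
\]
So $x\in Y$ if and only if $u=\Phi y$. As $U\cap\Lambda'=0$, this means that $u=0$ and $y\in\Lambda$. The image of $x$ in $H$ is then $y$.
\end{proof}

\subsection{Powers of an abelian variety}

\begin{proof}[Proof of Theorem \ref{main-quadratic}]
We pair off the places above $2$ and join the two places of each pair by a graph.\\

\noindent\emph{Step 1: the field.}
Let $F_1=F_0(A[4],\mu_4)$. The subspace $\Fil^1_vA[2]$ depends only on the place $v\mid2$ of $F_1$. Among the places above a fixed place of $F_0$, call two adjacent if their subspaces are complementary. The group $\Gal(F_1/F_0)$ is transitive on the vertices, so this graph is regular. Its degree is positive by the hypothesis on $A[2]$. By Hall's marriage theorem, there is a permutation $\tau$ of the places above $2$ such that $v$ and $\tau v$ are always adjacent.

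Let $F/F_1$ be a quadratic extension in which each $v\mid2$ splits, into $v_1$ and $v_2$. Pair $v_1$ with $(\tau v)_2$. The places of $F$ above $2$ are now partitioned into pairs $\{v,v'\}$ with equal local degrees and with $A[2]=\Fil^1_v\oplus\Fil^1_{v'}$. Let $T=(T_2A)^{\otimes i}(j)$, of weight $w=-i-2j$. Then $G_F$ acts trivially on $T/4$. As in the proof of Theorem \ref{main},
\begin{equation}\label{opposed}
\Fil^1_v\Tb\cap\Fil^1_{v'}\Tb=0\qquad\text{if }w\geq-1.
\end{equation}

\noindent\emph{Step 2: the character.}
Choose $S$ as above, containing the bad places of $A_F$. For each finite $v\in S$, choose $\xi_v,\epsilon_v\in F_v^\times/2$ with $(\xi_v,\epsilon_v)_v\neq0$. Let $Z_v\simeq\xi_v^\perp/\xi_v$ be the orthogonal complement of their span. It is zero for $v\nmid2$, and it is symplectic of dimension $[F_v:\bQ_2]$ for $v\mid2$.

For each pair choose an isometry $Z_v\simeq Z_{v'}$, and let $Z$ be the sum of their graphs. With $\xi=\sum_v\xi_v$, the subspace
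\[
\Lambda=\bF_2\xi\ \oplus\ \Bigl\{\sum_vn_v\epsilon_v:\sum_vn_v=0\Bigr\}\ \oplus\ Z
\]
is Lagrangian. Take $\alpha$ as in Lemma \ref{Lagrangian}. Let $\chi$ be the corresponding quadratic character and put $\Sigma=S\cup Q$. Then
\[
X=\{x\in\calO_{F,\Sigma}^\times/2\ :\ (x,\alpha)_v=0\text{ for all }v\in\Sigma\}
\]
maps isomorphically onto $\bF_2\xi\oplus Z$. Hence $X/\bF_2\alpha\simeq Z$.\\

\noindent\emph{Step 3: vanishing.}
At each finite $v\in S$, some element of $G_{F_v}$ acts on $T_\chi$ by $-1$ modulo $4$. So for every torsion-free quotient $T'$ of $T_\chi|_{G_{F_v}}$, the invariants of $T'[1/2]$ vanish, and those of $T'[1/2]/T'$ are $\frac12T'/T'$. The torsion classes in $H^1(F_v,T')$ are therefore the cocycles $g\mapsto(g-1)t/2$ with $t\in T'$. They reduce to $\xi_v\otimes\overline t$. In the same way, every element of $\alpha\otimes\Tb$ is the reduction of a torsion class in $H^1(G_{F,\Sigma},T_\chi)$.

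Let $w\geq-1$ and suppose that $H^1_f(F,V_\chi)\neq0$. Then some $x\in H^1(G_{F,\Sigma},T_\chi)$ maps into $H^1_f(F,V_\chi)$ and is not divisible by $2$ modulo torsion. Its reduction $\overline x$ lies in $(\calO_{F,\Sigma}^\times/2)\otimes\Tb$.

The module $T_\chi/4$ is a sum of copies of $(\bZ/4)(\chi)$. The Bockstein map of the latter is $y\mapsto y\cup y+\alpha\cup y$, and $y\cup y=y\cup(-1)=0$. Since $\overline x$ lifts modulo $4$, we get $\overline x\in X\otimes\Tb$.

For $v\mid2$, formula \eqref{local-dim} gives $H^1_f(F_v,V_\chi/\Fil^1_v)=0$. So the image of $x$ in $H^1(F_v,T_\chi/\Fil_v^1)$ is torsion. By the description of the torsion classes, the image of $\overline x$ in $Z_v\otimes\Tb$ lies in $Z_v\otimes\Fil^1_v\Tb$.

The images at $v$ and $v'$ correspond under $Z_v\simeq Z_{v'}$, so they vanish by \eqref{opposed}. Hence $\overline x\in\alpha\otimes\Tb$, and $x$ is divisible by $2$ modulo torsion. This contradiction proves $H^1_f(F,V_\chi)=0$.

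If $w\leq-1$, then $(V_\chi)^*(1)$ is a representation of the same form, of weight $-2-w\geq-1$. Thus every $V_\chi$ is minimal in its weight.\\

\noindent\emph{Step 4: conclusion.}
Let $B$ be the twist of $A_F$ by $\chi$. The representation $H^i_{\text{\'et}}(B^n_{\overline F},\bQ_2(j))$ is a direct summand of a sum of copies of $(V_2A)^{\otimes i}(j-i)\otimes\chi^i$. For odd $i$ we have $\chi^i=\chi$, so Step 3 applies.
\end{proof}

\end{document}
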